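\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{Estimation of Signal-to-Noise Ratios in High-Dimensional Regression Models with Arbitrary Unknown Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When covariates outnumber observations, signal-to-noise ratios such as heritability are usually estimated under a known design covariance or an independent-component model for the design. This paper studies the problem when the law of the $p$ covariates is arbitrary and unknown, and the coefficient vector only has bounded Euclidean norm. For possibly misspecified linear regression under a fourth-moment condition, we show that the minimax error from $n$ observations is of order $\min\{1,p/(n\log n)\}$ for all $p\ge n^{5/6}$. A one-pass estimator attains this rate and tolerates unknown dependence in the noise. For possibly misspecified generalized linear models, we show that the joint law of the response and the true linear predictor can be estimated consistently whenever $p=O(n)$. This gives consistent estimators of the signal strength for binary traits and of average treatment effects at every aspect ratio, with no model for the covariates. The range $p=O(n)$ is essentially the largest possible: the minimal logistic risk cannot be estimated consistently once $p/n$ grows like any iterated logarithm of $n$.
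\end{abstract}

\section{Introduction}
The signal-to-noise ratio (SNR) of a regression model measures how much of a response the covariates can explain. In genome-wide association studies it determines the heritability of a trait. There the number $p$ of covariates exceeds the sample size $n$ and the effects are dense, so the coefficient vector cannot be estimated consistently. That the SNR can nevertheless be estimated has been explained through properties of the random design.

One line of work analyzes the Gaussian random-effects likelihood under misspecification. Jiang et al.\ \cite{jiang} allow sparse random effects, and Dicker and Erdogdu \cite{de} allow fixed effects under a Gaussian design. Hu and Li \cite{hl} allow heteroscedastic or correlated noise and designs with independent symmetric entries. They leave out unknown feature covariance. Real genotypes are discrete and strongly dependent, and such dependence can bias the likelihood estimator \cite{md,hede}.

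Other methods also rely on a model for the design. The method of moments \cite{dicker} and EigenPrism \cite{janson} are calibrated to a known covariance. Without that knowledge, consistency fails when $p\ge n^{1+c}$ \cite{vg}. The closest positive result is due to Kong and Valiant \cite{kv}. They use polynomial approximation to estimate the noise variance when the covariates are an unknown bounded linear transform of independent variables and the linear model is correct. They leave open the misspecified non-isotropic case and general loss functions. Lu \cite{lu} treats linear functionals under an unknown, well-conditioned covariance. For generalized linear models and treatment effects with $p>n$, the methods of \cite{kv,cw,clm} use Gaussian or independent-component designs, mostly with known covariance. The survey \cite{survey} lists functional estimation and non-Gaussian designs among the main open directions in the proportional regime.

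The main contribution of this paper is to remove the model for the design and to find how large the dimension can then be. For linear regression, under a fourth-moment condition, consistent estimation is possible if and only if $p=o(n\log n)$, and we determine the minimax rate. For generalized linear models, every bounded Lipschitz functional of the true linear predictor is consistently estimable when $p=O(n)$. For the logistic link this fails as soon as $p\ge n\log\log\cdots\log n$, with any fixed number of logarithms.

Several ingredients have precedents. The gain of a factor $\log n$ by polynomial approximation, and the matching lower bounds by moment matching, come from functional estimation on large alphabets \cite{vv,wy,osw}. Zeng et al.\ \cite{zeng} prove a lower bound of the same order for treatment effects with a categorical covariate. Our linear estimator combines averaged stochastic gradient descent \cite{bm} with extrapolation. Like higher-order influence function estimators \cite{robins}, it estimates a polynomial in the covariance without bias. The logistic lower bound uses secret sharing with simple reconstruction, in the spirit of \cite{bivw}.

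The rest of the paper is arranged as follows. Section \ref{sec:methods} describes the models and the estimators, and Section \ref{sec:main} states the results. Section \ref{sec:proofs} proves them, and Section \ref{sec:disc} discusses remaining questions. Standard tools and the proofs of the supporting lemmas are in the appendix.

\section{Methods}\label{sec:methods}
We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_q$ for the $L^q$ norm of a random variable, and $[u]_H=\max\{-H,\min\{u,H\}\}$.

\subsection{High-dimensional Linear Models with Arbitrary Designs}
Let $(x_i,y_i)\in\R^p\times\R$, $i\le n$, be independent observations with
\begin{equation}\label{eq:model}
\|x_i\|^2\le p,\qquad \E x_ix_i^\top=\Sigma,\qquad y_i=x_i^\top\beta+\varepsilon_i,\qquad \E x_i\varepsilon_i=0 .
\end{equation}
The first condition holds for any covariates with entries in $[-1,1]$. The unknown matrix $\Sigma$ may be singular or have eigenvalues of order $p$. The last condition only says that $x_i^\top\beta$ is the best linear predictor. The targets are
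\[
\rho=\beta^\top\Sigma\beta,\qquad \sigma_0^2=\frac1n\sum_i\E\varepsilon_i^2,\qquad \gamma_0=\rho/\sigma_0^2 .
\]
We use the moment condition
\begin{equation}\label{eq:moment}
\frac1n\sum_i\E\varepsilon_i^4\le K,\qquad \E\{x_i^\top(I-\Sigma/p)^t\beta\}^4\le K\quad\text{for all $i$ and all integers }t\ge0 .
\end{equation}
The second part concerns only the directions visited by population gradient descent. It holds with $K=C\rho^2$ if $\E(x_i^\top v)^4\le C(v^\top\Sigma v)^2$ for all $v$. It also holds for a categorical covariate with bounded responses, for which that inequality fails.

\subsection{An Extrapolated Stochastic Gradient Estimator}
For an integer $k\ge0$, define the polynomial $Q_k(z)=\sum_{j=0}^kc_jz^j$ by
\[
Q_k(\cos^2\theta)=\frac{\sin((2k+1)\theta)}{(2k+1)\sin\theta}.
\]
The definition and the three-term recursion for Chebyshev polynomials give, for $z\in[0,1]$,
\begin{equation}\label{eq:Q}
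Q_k(1)=1,\qquad |Q_k(z)|\le1,\qquad (1-z)Q_k(z)^2\le(2k+1)^{-2},\qquad \sum_j|c_j|\le6^k .
\end{equation}
Suppose $n\ge3(k+1)$. Put $m=\lfloor n/(3k+3)\rfloor$ and $N=m(k+1)$, and take three disjoint subsamples of size $N$. On the first, compute
\[
b_0=0,\qquad b_t=b_{t-1}+\frac1p\,x_t(y_t-x_t^\top b_{t-1}),\qquad \hat\beta=\sum_{t=0}^{N-1}a_tb_t,\qquad a_t=\frac{c_{\lfloor t/m\rfloor}}m .
\]
Compute $\hat\beta'$ in the same way on the second. Summing over the third subsample, set
\[
\hat\rho=\frac1N\sum_i\bigl\{y_i^2-(y_i-x_i^\top\hat\beta)(y_i-x_i^\top\hat\beta')\bigr\}.
\]
Finally let $\hat\sigma^2=n^{-1}\sum_{i\le n}y_i^2-\hat\rho$ and $\hat\gamma=\hat\rho/\hat\sigma^2$. The cost is $O(np)$ operations.

The weights $a_t$ oscillate, so $\hat\beta$ is a noisy predictor. Its mean, however, is as accurate as gradient descent after about $nk$ steps. Its noise is spread over many directions and nearly cancels in the cross product.

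\subsection{Generalized Linear Models}
Now let the observations be i.i.d.\ copies of $o=(x,a,y)$, possibly with further recorded variables. Here $a\in\{0,1\}$ indicates that the response is observed, and $y=0$ when $a=0$. With complete data, $a\equiv1$. Fix a continuous strictly increasing function $\phi$ and constants $B,\pi_0>0$. Let $\mathcal G_p$ be the class of laws for which $\|x\|^2\le p$, $\P(a=1\mid x)\ge\pi_0$, and some $\beta$ satisfies
\begin{equation}\label{eq:glm}
\E\bigl[a\,x\{y-\phi(x^\top\beta)\}\bigr]=0,\qquad \max\bigl\{\|\beta\|,\ \|x^\top\beta\|_2,\ \|\phi(x^\top\beta)\|_4,\ \|y\|_4\bigr\}\le B .
\end{equation}
By monotonicity, $x^\top\beta$ is almost surely unique. The model is correctly specified if $\E[y\mid x,a=1]=\phi(x^\top\beta)$, but we do not require this. The target is
\[
\psi_h=\E\,h(o,x^\top\beta),
\]
where $h$ is a known function, bounded by one and $1$-Lipschitz in its second argument.

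The estimator, constructed in Section \ref{sec:pfglm}, again follows population gradient descent through noisy unbiased copies of its iterates. Each step now requires a nonlinear function of the \emph{mean} of a noisy quantity. Multiplying independent copies would use up the sample. Instead we multiply copies computed on almost the same data and extrapolate in their overlap.

\section{Main Results}\label{sec:main}
We first give matching upper and lower bounds for linear regression. We then state the consistency theorem for generalized linear models and its converse.

\subsection{The Minimax Rate for Linear Models}
\begin{theorem}\label{thm:upper}
Under \eqref{eq:model} and \eqref{eq:moment}, for a numerical constant $C$,
\[
0\le\rho-\E\hat\rho\le\frac{6p\|\beta\|^2}{n(k+1)},\qquad \Var(\hat\rho)\le C(k+1)^46^{4k}\frac K{\sqrt n}.
\]
In particular, for $k=\lfloor(\log n)/80\rfloor$,
\begin{equation}\label{eq:rate}
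\|\hat\rho-\rho\|_2+\|\hat\sigma^2-\sigma_0^2\|_2\le C\Bigl(\frac{p\|\beta\|^2}{n\log n}+\sqrt K\,n^{-1/5}\Bigr).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\mathcal L_p$ be the class of laws with $\|x\|^2=p$, $\E x=0$, $y\in\{\pm1\}$, $\E[y\mid x]=x^\top\beta$ and $\|\beta\|\le1$ that satisfy \eqref{eq:moment} with $K=3$. There is $c>0$ such that, for $n$ i.i.d.\ observations with $n$ large and any $p\ge\sqrt n$,
\[
\inf_{\tilde\rho}\sup_{\mathcal L_p}\P\Bigl(|\tilde\rho-\rho|\ge c\min\Bigl\{1,\frac p{n\log n}\Bigr\}\Bigr)\ge\frac13 .
\]
The same bound holds for $\sigma_0^2$ and $\gamma_0$.
\end{theorem}

Thus, for $\|\beta\|\le1$, fixed $K\ge3$ and $p\ge n^{5/6}$, the minimax error for $\rho$ is of order $\min\{1,p/(n\log n)\}$. In the proportional regime it is of order $1/\log n$.

\begin{corollary}[Dependent noise and confidence intervals]\label{cor:dep}
Let $K$ be fixed and $k=\lfloor(\log n)/80\rfloor$. Suppose that the $x_i$ are i.i.d.\ and centered with $\|x_i\|^2\le p$, that $\varepsilon$ is independent of the design with an arbitrary joint law, and that \eqref{eq:moment} holds. Then the bounds on $\hat\rho$ in Theorem \ref{thm:upper} remain valid. If $\|\beta\|\le B$, the interval
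\[
\Bigl[\hat\rho-n^{-1/6},\ \hat\rho+n^{-1/6}+\frac{6pB^2}{n(k+1)}\Bigr]
\]
covers $\rho$ with probability tending to one. If also $p=o(n\log n)$ and $\|\varepsilon\|^2/n\to\sigma_0^2>0$ in probability, then $\hat\gamma-\gamma_0\to0$ in probability.
\end{corollary}

\subsection{Consistency for Generalized Linear Models}
\begin{theorem}\label{thm:glm}
For every $R<\infty$ there are estimators $\hat\psi_h$ such that
\[
\lim_{n\to\infty}\ \sup_{p\le Rn}\ \sup_h\ \sup_{\mathcal G_p}\ \E|\hat\psi_h-\psi_h|=0 .
\]
For correctly specified models, the condition $\|x\|^2\le p$ can be weakened to $\E\|x\|^2\le p$.
\end{theorem}

For a fully observed response $y\in\{0,1\}$, the analogue of the residual variance is the minimal logistic risk
\[
V=\min_b\E\{\log(1+e^{x^\top b})-y\,x^\top b\}.
\]

\begin{corollary}\label{cor:glm}
Let $p=O(n)$. The following are uniformly consistently estimable.
\begin{enumerate}[(i)]
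\item The signal strength $\E(x^\top\beta)^2$, over the laws in $\mathcal G_p$ with $\|x^\top\beta\|_4\le B$.
\item The risk $V$, over $\mathcal G_p$ with logistic $\phi$ and complete binary responses.
\item The mean $\E\{\E[y\mid x,a=1]\}$, when $|y|\le1$, $\E\|x\|^2\le p$ and $\P(a=1\mid x)\ge\pi_0$, and a specified one of $\E[y\mid x,a=1]$ and $\P(a=1\mid x)$ equals $\phi(x^\top\beta)$, with $\phi$ Lipschitz and $\|\beta\|,\|x^\top\beta\|_2\le B$. The other function is unrestricted.
\end{enumerate}
\end{corollary}

Applying (iii) to each arm of an unconfounded study gives the average treatment effect. For the converse, write $\log_{(j)}$ for the $j$-fold iterated logarithm.

\begin{theorem}\label{thm:tower}
Let $\phi$ be logistic, $B=1$, $a\equiv1$ and $y\in\{0,1\}$. For every $j\ge1$ there is $c>0$ such that, if $p\ge n\log_{(j)}n$,
\[
\liminf_{n\to\infty}\ \inf_{\tilde V}\sup_{\mathcal G_p}\P(|\tilde V-V|\ge c)\ge\frac14 .
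\]
\end{theorem}

\subsection{Remarks}
Bounded $\|\beta\|$ is the scaling used in \cite{de,hl}, and some such bound is necessary \cite[Theorem 3]{kv}. A condition beyond second moments is also needed for linear regression. Compare the law $(x,y)=(e_1,1)$ with its mixture that gives probability $1/p$ to $(\sqrt p\,e_1,0)$. The values of $\rho$ are $1$ and about $1/2$, yet the samples differ by at most $n/p$ in total variation. For the identity link, Corollary \ref{cor:glm}(i) shows that the case $t=0$ of \eqref{eq:moment} already suffices for consistency with i.i.d.\ data when $p=O(n)$.

Theorem \ref{thm:lower} does not depend on large entries in the design. When $p$ is a power of two, a Hadamard rotation turns its covariates into vectors in $\{\pm1\}^p$. Faster rates are available under the narrower design models of \cite{hl,kv}.

Theorem \ref{thm:glm} gives no rate. At any fixed accuracy its estimator runs in polynomial time, but the constants are far too large for practical use.

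\section{Proof of the Main Results}\label{sec:proofs}
\subsection{Supporting Lemmas}
The first two lemmas concern linear regression. Put $A=(k+1)6^k$, so that $|a_t|\le A/N$.

\begin{lemma}\label{lem:cov}
Under \eqref{eq:model} and \eqref{eq:moment}, the covariance matrix $S$ of $\hat\beta$ satisfies
\[
\tr(\Sigma S)\le CA^2\sqrt K,\qquad S\preceq CA^2\sqrt{K/N}\,\bigl(\Sigma+\tfrac pNI\bigr)^{-1}.
\]
\end{lemma}

\begin{lemma}\label{lem:priors}
For each $k\ge1$ there are probability measures $\nu_0,\nu_1$ on $[1,289k^2]$ with the same first $k$ moments, with mean at most $C$, and with $\int t^{-1}\,d(\nu_1-\nu_0)\ge c$. Here $c,C>0$ are numerical constants.
\end{lemma}

The next three lemmas are used for Theorem \ref{thm:glm}.

\begin{lemma}[Whitening]\label{lem:white}
Let $x,x_1,\dots,x_n$ be i.i.d.\ with $\|x\|^2\le p\le Rn$. Put $\hat A=I+n^{-1}\sum_ix_ix_i^\top$ and $w=\hat A^{-1/2}x$. With probability $1-O(1/n)$ over $x_1,\dots,x_n$, the conditional law of $w$ satisfies, for all $\theta\in\R^p$,
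\[
\|w^\top\theta\|_{3/2}\le C_0\|\theta\|,\qquad \|w^\top\theta\|_2\le C_0(\log n)\|\theta\| .
\]
The constants depend only on $R$.
\end{lemma}

\begin{definition}
Fix a map $w=w(o)\in\R^p$ and an i.i.d.\ sample $o_1,\dots,o_n$. A \emph{network} is a function $F(o)$, depending on the sample, built by finitely many steps of the following kinds.
\begin{enumerate}[(N1)]
\item Take a bounded function of $o$ that does not depend on the sample.
\item Add or multiply two networks.
\item Given networks $F_1,\dots,F_L$, fixed index sets $I_1,\dots,I_L$ and $H>0$, form
\[
\Bigl[\frac1n\,w(o)^\top\sum_{l\le L}\sum_{i\in I_l}w(o_i)F_l(o_i)\Bigr]_H .
\]
\end{enumerate}
Its \emph{size} is the largest of the number of steps, the bounds in (N1), and the values of $L$ and $H$. We write $\bar F(o)$ for its expectation over the sample, with $o$ fixed.
\end{definition}

\begin{lemma}[Functions of a mean]\label{lem:compose}
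Let $U$ be a network that uses only the observations in an index set $\mathcal S$. Let $\mathcal S'$ be a disjoint set of at least $\alpha n$ indices. Let $f(o,u)$ be bounded, with a modulus of continuity in $u$ that does not depend on $o$. For every $\epsilon>0$ and large $n$, there is a network $F$ using only $\mathcal S\cup\mathcal S'$ such that
\[
|\bar F(o)-f(o,\bar U(o))|\le\epsilon\qquad\text{for all $o$ and all laws of the observations.}
\]
The size of $F$ is bounded in terms of $\alpha$, $\epsilon$, the size of $U$, and the bound and modulus of $f$.
\end{lemma}

\begin{lemma}[Concentration]\label{lem:conc}
Suppose $\|w\|^2\le p\le Rn$ and $\|\E ww^\top\|\le C_0^2\log^2n$. Let $Z=|I|^{-1}\sum_{i\in I}F(o_i)$, where $|I|\ge\alpha n$ and $F$ is a network of bounded size. Then $\E|Z-\E Z|\to0$, uniformly over such networks and laws.
\end{lemma}

The last lemma describes the code used for Theorem \ref{thm:tower}. Fix $T$, powers of two $1=d_0<d_1<\dots<d_T$, and a multiple $N$ of $d_T$. Let $G_1,\dots,G_T$ be independent $N\times N$ block diagonal matrices. The consecutive blocks of $G_t$ have size $d_t$ and independent $\mathcal N(0,1/d_t)$ entries. A block is replaced by zero if its norm exceeds $3$ or one of its entries exceeds $d_t^{-1/3}$ in absolute value.

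Let $\nu$ be the probability density proportional to $\{\sin(u/4)/u\}^4$. Given $b^T\in\{\pm1\}^N$, encode it as follows for $t=T,\dots,1$:
\begin{enumerate}[(i)]
\item draw independent $u_i$ with densities $\nu(u)(1+b_i^t\sin3u)$, and put $z=G_t^\top u$;
\item draw independent signs $b_i^{t-1}$ with means $\sin z_i$.
\end{enumerate}
Decode by $\bar v^0=b^0$ and $\bar v^t=\tanh(G_t\bar v^{t-1})$, applied coordinatewise.

\begin{lemma}\label{lem:code}
\begin{enumerate}[(a)]
\item Given the matrices and $b^t$, any set of at most $d_t^{1/3}$ coordinates of $b^{t-1}$ in one block of $G_t$ has a law that does not depend on $b^t$.
\item There is $\kappa_T>0$ such that $N^{-1}(b^T)^\top\bar v^T\to\kappa_T$ in probability as $d_1\to\infty$, uniformly in $b^T$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:upper}}
We have $\E b_t=\beta-(I-\Sigma/p)^t\beta$ and $\sum_ta_t=1$. Hence $e=\E\hat\beta-\beta$ equals $-F(\Sigma)\beta$, where, with $u=1-z/p$,
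\[
F(z)=\sum_ta_tu^t=Q_k(u^m)\,\frac{1-u^m}{m(1-u)} .
\]
The spectrum of $\Sigma$ lies in $[0,p]$. There $1-u^m\le m(1-u)$, so \eqref{eq:Q} gives $|F|\le1$ and
\[
zF(z)^2\le\frac pm(1-u^m)Q_k(u^m)^2\le\frac p{m(2k+1)^2}\le\frac{6p}{n(k+1)} .
\]
By \eqref{eq:model},
\begin{equation}\label{eq:cond}
\E[\hat\rho\mid\hat\beta,\hat\beta']=\rho-(\hat\beta-\beta)^\top\Sigma(\hat\beta'-\beta).
\end{equation}
The two runs are independent with the same mean. Thus $\rho-\E\hat\rho=e^\top\Sigma e$, which proves the bias bound. Also $e^\top\Sigma e\le\rho\le\sqrt K$.

Let $S,S'$ be the covariances of $\hat\beta,\hat\beta'$, and put $\delta=CA^2\sqrt{K/N}$. By Lemma \ref{lem:cov}, $\Sigma^{1/2}S\Sigma^{1/2}\preceq\delta I$ and $x_i^\top Sx_i\le\delta N$, and likewise for $S'$. The variance of \eqref{eq:cond} is therefore
\[
e^\top\Sigma(S+S')\Sigma e+\tr(\Sigma S\Sigma S')\le C\delta A^2\sqrt K .
\]
For $i$ in the third subsample, put $r_i=y_i-x_i^\top\E\hat\beta$. By \eqref{eq:moment}, $\|r_i\|_4\le\|\varepsilon_i\|_4+AK^{1/4}$. The expected conditional variance of $\hat\rho$ is at most
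\[
\frac2{N^2}\sum_i\E\bigl\{y_i^4+(r_i^2+x_i^\top Sx_i)(r_i^2+x_i^\top S'x_i)\bigr\}\le\frac{CA^4K}N+C\delta A^2\sqrt K,
\]
where we used $\E(x_i^\top Sx_i)^2\le\delta N\tr(\Sigma S)$. As $N\ge n/6$, the variance bound follows. For the stated $k$ we have $A^2\le Cn^{1/20}$. Finally, $n^{-1}\sum_iy_i^2$ has mean $\rho+\sigm_0^2$ and variance at most $CK/n$. This proves \eqref{eq:rate}.

\subsection{Proof of Theorem \ref{thm:lower}}
Take $k=\lceil2\log n\rceil$ and the measures of Lemma \ref{lem:priors}, with common mean $\tau$. Put
\[
\lambda=\frac1{10^4nk},\qquad J=\min\{p-1,\lfloor1/(2\tau\lambda)\rfloor\},\qquad\text{so that}\quad J\lambda\asymp\min\Bigl\{1,\frac p{n\log n}\Bigr\}.
\]
Under hypothesis $i\in\{0,1\}$, draw $t_1,\dots,t_J$ independently from $\nu_i$. Define a measure $\Lambda$ giving mass $\lambda(t_j\pm\frac12)/2$ to the points $(\sqrt p\,e_j,\pm1)$ for $j\le J$, and mass $(1-J\lambda\tau)/2$ to each of $(\sqrt p\,e_{J+1},\pm1)$. Its total mass $Z$ has mean one and variance $O(k^4/J)=o(1)$. Draw $(x,y)$ from $\Lambda/Z$ and multiply it by an independent random sign.

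Then $\E[y\mid x]=x^\top\beta$, with $\beta_j=1/(2t_j\sqrt p)$ for $j\le J$ and $\beta_j=0$ otherwise. Since $\Sigma$ is diagonal, $|x^\top(I-\Sigma/p)^t\beta|\le1/2$, and the law lies in $\mathcal L_p$. Moreover,
\[
\frac\rho{J\lambda}=\frac1{4ZJ}\sum_j\frac1{t_j}=\frac14\int t^{-1}d\nu_i+o_P(1).
\]
So the hypotheses separate $\rho$ by a constant multiple of $J\lambda$. The same is true of $\sigma_0^2=1-\rho$ and $\gamma_0=\rho/(1-\rho)$.

A Poisson process with intensity $2n\Lambda$ has at least $n$ points with probability tending to one, so it suffices to compare the two mixtures of such processes. The two counts in cell $j$ can be generated from one Poisson count with mean $2n\lambda(t_j-\frac12)$: split it evenly at random, and add a Poisson$(n\lambda)$ count to the positive label. That mean is at most $L=0.06k$, and its first $k$ moments agree under the two hypotheses. Expanding the Poisson probabilities in powers of the mean bounds the total variation distance in one cell by
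\[
\sum_{l>k}\frac{(2L)^l}{l!}\le\sum_{l>k}e^{-l}\le e^{-k}.
\]
The cells are independent and $Je^{-k}\to0$. The two error probabilities of any test therefore sum to at least $1-o(1)$, which proves the theorem.

\subsection{Proof of Theorem \ref{thm:glm}}\label{sec:pfglm}
Fix $\epsilon\in(0,1)$. We construct an estimator in $[-1,1]$ whose risk is at most $9\epsilon+o(1)$, uniformly. Letting $\epsilon$ decrease slowly with $n$ then proves the theorem.

After changing $R$, we may assume there are $2n$ observations. Use $n$ of them to form $\hat A$. Put $w=\hat A^{-1/2}x$, $\theta^*=\hat A^{1/2}\beta$ and $u^*=w^\top\theta^*=x^\top\beta$. By Markov's inequality, outside an event of probability $\epsilon+o(1)$, the conclusion of Lemma \ref{lem:white} holds and $\|\theta^*\|^2\le D^2:=2B^2/\epsilon$. Condition on such a pilot sample. By duality,
\begin{equation}\label{eq:dual}
\|\E[g\,w]\|\le C_0\|g\|_3\qquad\text{for every function $g$ of $o$.}
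\end{equation}

\subsubsection*{Inexact population gradient descent}
Let $M_0=B/\sqrt\epsilon$, and let $\omega>0$ be the minimum of $|\phi(u\pm\epsilon)-\phi(u)|$ over $|u|\le M_0$. Choose $s$ so large that
\[
\frac{(D+2)^2}{2\pi_0s}\le\epsilon^2\omega,\qquad \delta:=\frac1{4C_0s}\le1 .
\]
Write $\phi_M(u)=\phi([u]_M)$. By \eqref{eq:glm} and H\"older's inequality, we can fix $M\ge M_0+1$, uniformly over the class, such that
\[
e=a\{\phi_M(u^*)-\phi(u^*)+y-[y]_M\}\qquad\text{satisfies}\quad\|e\|_3\le\delta .
\]
Put $G=C_0(\sup|\phi_M|+M+1)$, $T=\lceil s^2G^2\rceil$ and $\eta=s/T$. Consider any recursion with $\theta_0=0$, $u_t=w^\top\theta_t$ and
\begin{equation}\label{eq:gd}
\theta_{t+1}=\theta_t-\eta\,\E[g_tw],\qquad \bigl\|g_t-a\{\phi_M(u_t)-[y]_M\}\bigr\|_3\le\delta .
\end{equation}
Let $\Delta_t=\|\theta_t-\theta^*\|$ and $\Gamma_t=\E[\{\phi_M(u_t)-\phi_M(u^*)\}(u_t-u^*)]\ge0$. We have
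\[
a\{\phi_M(u_t)-[y]_M\}=a\{\phi_M(u_t)-\phi_M(u^*)\}+e+a\{\phi(u^*)-y\},
\]
and the last term is orthogonal to $w$. Hence \eqref{eq:dual} and $\P(a=1\mid x)\ge\pi_0$ give
\[
\Delta_{t+1}^2\le\Delta_t^2-2\eta\pi_0\Gamma_t+4\eta C_0\delta\Delta_t+\eta^2G^2 .
\]
Summing, with $\Delta=\max_{t\le T}\Delta_t$,
\[
\Delta_t^2+2\eta\pi_0\sum_{l<t}\Gamma_l\le D^2+\Delta+1,\qquad t\le T .
\]
Thus $\Delta\le D+2$ and $T^{-1}\sum_{t<T}\Gamma_t\le\epsilon^2\omega$. The integrand of $\Gamma_t$ is at least $\epsilon\omega$ when $|u^*|\le M_0$ and $|u_t-u^*|>\epsilon$. Since $\P(|u^*|>M_0)\le\epsilon$, the average of $\P(|u_t-u^*|>\epsilon)$ over $t<T$ is at most $2\epsilon$. Therefore
\begin{equation}\label{eq:approx}
\Bigl|\frac1T\sum_{t<T}\E h(o,u_t)-\psi_h\Bigr|\le5\epsilon .
\end{equation}

\subsubsection*{Construction of the estimator}
Split the remaining sample into $3T+1$ batches of size $m=\lfloor n/(3T+1)\rfloor$, and set $\hat\theta_0=0$. Given $\hat\theta_t$, put $U_t(o)=[w^\top\hat\theta_t]_{H_t}$, with $H_t$ chosen below. Apply Lemma \ref{lem:compose} twice, each time with one new batch. This gives networks $F_t$ and $F_t'$ with
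\[
\bigl|\bar F_t(o)-a\{\phi_M(\bar U_t(o))-[y]_M\}\bigr|\le\delta/2,\qquad \bigl|\bar F'_t(o)-h(o,\bar U_t(o))\bigr|\le\epsilon .
\]
With a third new batch $I_t$, set
\[
\hat\theta_{t+1}=\hat\theta_t-\frac\eta m\sum_{i\in I_t}w_iF_t(o_i).
\]
Since $I_t$ is independent of $F_t$, the means $\theta_t=\E\hat\theta_t$ obey the recursion in \eqref{eq:gd} with $g_t=\bar F_t$.

We check the error condition in \eqref{eq:gd} by induction. Suppose $F_0,\dots,F_{t-1}$ have bounded size. Then they are bounded, and \eqref{eq:dual} gives
\[
\E\Bigl\|\frac1m\sum_{i\in I_l}w_iF_l(o_i)\Bigr\|^2\le\Bigl(C_0^2+\frac pm\Bigr)\sup|F_l|^2,\qquad l<t .
\]
So $\E\|\hat\theta_t\|^2\le C_t$, where $C_t$ does not depend on $n$, $p$, the law or $H_t$. By Lemma \ref{lem:white},
\[
\|\bar U_t-u_t\|_1\le H_t^{-1/2}\,\E|w^\top\hat\theta_t|^{3/2}\le H_t^{-1/2}C_0^{3/2}C_t^{3/4}.
\]
The function $\phi_M$ is bounded and uniformly continuous. We can thus choose a constant $H_t$ for which $\|\bar U_t-u_t\|_1\le\epsilon$ and $\|\phi_M(\bar U_t)-\phi_M(u_t)\|_3\le\delta/2$. Then \eqref{eq:gd} holds at step $t$, and $U_t,F_t,F_t'$ have bounded size.

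Let $Z$ be the average of $T^{-1}\sum_{t<T}F'_t(o_i)$ over the last batch, and put $\hat\psi_h=[Z]_1$. By \eqref{eq:approx}, $|\E Z-\psi_h|\le7\epsilon$. By Lemma \ref{lem:conc}, $\E|Z-\E Z|\to0$. The exceptional pilot samples add at most $2\epsilon+o(1)$ to the risk, as required.

Finally, suppose the model is correct and only $\E\|x\|^2\le p$. Replace $x$ by $L^{-1/2}x1\{\|x\|^2\le Lp\}$ and $\beta$ by $\sqrt L\beta$, keeping the original $x$ as a recorded variable. The new law lies in $\mathcal G_p$ with a larger $B$, and $\psi_h$ changes by at most $2/L$. Let $L$ grow slowly.

\subsection{Proof of Theorem \ref{thm:tower}}
We hide one sign in the code, so that the sample misses it but the population minimizer decodes it.

Take $T=j+1$. Let $d_T$ be the least power of two above $(\log n)^5$, and for $t=T,\dots,2$ let $d_{t-1}$ be the least power of two above $(\log d_t)^5$. Then $d_1\asymp(\log_{(j+1)}n)^5$. Let $N$ be the largest multiple of $d_T$ below $n\log_{(j)}n/(200(T+1))$. For $s\in\{\pm1\}$, encode $b^T=(s,\dots,s)$.

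\subsubsection*{Embedding the decoder}
Use coordinates $v=(v^0,\dots,v^T)\in(\R^N)^{T+1}$, with normalized norm $|v^t|=\|v^t\|/\sqrt N$. We describe a covariate vector by its linear predictor $u$, a linear form in $v$. Let $i$ be uniform on $\{1,\dots,N\}$, let $g$ be uniform on $\{\pm1\}^N$, and let $\delta>0$ be a small constant. Define laws $P_+$ and $P_-$ as the normalized mixtures of the following types of observation.
\[
\begin{array}{llll}
\text{type}&\text{weight}&u&y\\\hline
\text{input}&1&\delta^2v_i^0/2&(1+b_i^0)/2\\
\text{link, }1\le t\le T&\delta^{3t}&2(G_tv^{t-1})_i-\delta^2v_i^t/2&\text{fair coin}\\
\text{anchor, }0\le t\le T&\delta^{3t}&\delta\,g^\top v^t/\sqrt N&\text{fair coin}\\
\text{probe}&\delta^{3T+3}&v_i^T&1\text{ under }P_+,\ 0\text{ under }P_-
\end{array}
\]
The logistic loss is $\ell(u)-(y-\frac12)u$, where $\ell(u)=\log(2\cosh(u/2))$. The anchors make the risk coercive, so it has a minimizer $v_\pm$ under $P_\pm$.

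Fix all blocks except $v^t$, and divide the unnormalized risk by $\delta^{3t+2}$. Put $f=\tanh(G_tv^{t-1})$, or $f=b^0$ if $t=0$. The following estimates are uniform over $|v^t|\le2$. The anchor contributes a constant plus $|v^t|^2/8+O(\delta^2)$. The input or link at level $t$ contributes a constant plus $-f^\top v^t/(4N)+O(\delta^2)$, because $\ell'(2u)=\frac12\tanh u$ and $\ell''\le\frac14$. The next link, or the probe, contributes a constant plus $O(\delta)$, because $\ell$ is Lipschitz and $\|G_{t+1}\|\le3$. The total is a constant plus
\[
|v^t-f|^2/8+O(\delta).
\]
Since $|f|\le1$, convexity places the minimizer within $O(\sqrt\delta)$ of $f$. By induction on $t$,
\begin{equation}\label{eq:embed}
|v_\pm^t-\bar v^t|\le C_T\sqrt\delta,\qquad 0\le t\le T .
\end{equation}

Each linear form above has Euclidean norm at most $7$. Take $x$ to be $\sqrt p/7$ times its coefficient vector, padded with zeros, and $\beta=7v_\pm/\sqrt p$. For small $\delta$, \eqref{eq:embed} gives $\|\beta\|\le1$ and $\|x^\top\beta\|_2\le1$. The first-order condition is the equation in \eqref{eq:glm}. Hence $P_\pm\in\mathcal G_p$.

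Let $q>0$ be the probability of a probe. The risk under $P_-$ minus the risk under $P_+$ is $qN^{-1}\sum_iv_i^T$. So $V(P_-)-V(P_+)$ lies between the values of this expression at $v_-$ and at $v_+$. Choose $\delta$ with $C_T\sqrt\delta\le\kappa_T/4$. By Lemma \ref{lem:code}(b), with probability tending to one,
\begin{equation}\label{eq:gap}
s\{V(P_-)-V(P_+)\}\ge q\kappa_T/2 .
\end{equation}

\subsubsection*{The sample does not reveal the sign}
Consider a Poisson$(2n)$ number of observations from $P_+$. Call $b_i^0$ exposed if an input observation with index $i$ occurs. Call a block of $G_t$, and all coordinates of $b^t$ in it, exposed if it contains more than $d_t^{1/3}$ exposed coordinates of $b^{t-1}$. The exposure pattern is independent of the code.

Condition on this pattern and on the matrices. Blocks are encoded independently. So by Lemma \ref{lem:code}(a), the law of the exposed part of $b^{t-1}$ given $b^t$ depends only on the exposed part of $b^t$. If no block of $G_T$ is exposed, the law of the data does not depend on $s$.

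Let $\alpha_t$ be the probability that a given block at level $t$ is exposed, so that $\alpha_0\le2n/N$. Different blocks at one level are exposed independently. For large $n$, exposure at level $t$ needs at least $d_t^{1/3}/d_{t-1}\ge d_t^{1/4}$ exposed blocks at level $t-1$. Hence
\[
d_t\alpha_{t-1}\le1/e\qquad\text{implies}\qquad\alpha_t\le\exp(-d_t^{1/4}).
\]
The premise holds at $t=1$, since $d_1=o(\log_{(j)}n)$. It then holds for each $t\le T$, since $d_{t-1}\ge(\log d_t)^5$. Thus $N\alpha_T\to0$, and the total variation distance between the data laws for $s=\pm1$ tends to zero. The same follows for $n$ observations.

Flipping the probe labels turns a sample from $P_+$ into one from $P_-$. Suppose an estimator of $V$ errs by $c=q\kappa_T/4$ or more with probability at most $r$ on $\mathcal G_p$. Applying it to both samples, \eqref{eq:gap} gives a test of $s$ whose two error probabilities are each at most $2r+o(1)$. Therefore $r\ge1/4-o(1)$.

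\subsection{Proofs of Corollaries \ref{cor:dep} and \ref{cor:glm}}
For Corollary \ref{cor:dep}, condition on $\varepsilon$. Since $\E x_i=0$, \eqref{eq:model} holds, and \eqref{eq:moment} holds with $K+n^{-1}\sum_i\varepsilon_i^4$ in place of $K$. The conditional mean of $\hat\rho$ does not depend on $\varepsilon$, and the variance bound is linear in $K$. So the bounds of Theorem \ref{thm:upper} hold unconditionally. Chebyshev's inequality gives the coverage. The last claim follows from $\|y\|^2/n=\rho+\|\varepsilon\|^2/n+o_P(1)$.

For Corollary \ref{cor:glm}(i) and (ii), apply Theorem \ref{thm:glm} to rescaled truncations of $u^2$ and of the logistic loss. The moment bounds make the truncation errors uniformly small. For (iii) under the outcome model, use a multiple of $h=[\phi(u)]_1$. Under the model for $\P(a=1\mid x)$, treat $a$ as a fully observed response and use a multiple of $h=ay/\max\{\phi(u),\pi_0\}$.

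\section{Discussion}\label{sec:disc}
In the proportional regime, the SNR can be estimated without any model for the dependence among covariates, for both continuous and binary responses. The price for linear regression is a logarithmic rate. Beyond that regime, linear and logistic regression behave differently: the first allows any $p=o(n\log n)$ under \eqref{eq:moment}, while the second does not allow even an iterated-logarithm factor.

Three questions are left open. We do not know whether the rate \eqref{eq:rate} holds under the case $t=0$ of \eqref{eq:moment} alone. In Theorem \ref{thm:lower} the noise variance depends on the covariates, so noise independent of the design might permit a faster rate. Finally, the laws in Theorem \ref{thm:tower} are misspecified, and the threshold for correctly specified logistic models may be higher.

\appendix
\section{Preliminaries}
We use four standard results.
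\begin{enumerate}[(P1)]
\item \emph{Orthogonal decomposition} \cite{es}. Let $U,U'$ be square-integrable functions of finitely many independent variables. In $U'$, keep each variable with probability $r$ and otherwise resample it, independently. The expected product with $U$ is then $\sum_{d\ge0}r^d\lambda_d$, where $\lambda_0=\E U\,\E U'$ and $\sum_d|\lambda_d|\le\|U\|_2\|U'\|_2$.
\item \emph{PAC-Bayes inequality} \cite{catoni}. Let $f_b$ be functions with values in $[0,1]$, let $\Pi$ be a prior on $b$, and let $P_n$ be the empirical measure of $n$ draws from $P$. With probability at least $1-\delta$, every probability measure $\Pi'$ satisfies
\[
(1-e^{-1})\int Pf_b\,d\Pi'\le\int P_nf_b\,d\Pi'+\frac{\mathrm{KL}(\Pi'\|\Pi)+\log(1/\delta)}n .
\]
\item \emph{Matrix Chernoff inequality} \cite{tropp}. Let $X_i$ be independent positive semidefinite $p\times p$ matrices of norm at most $L$. If $t\ge e^2\|\sum_i\E X_i\|$, then $\P(\|\sum_iX_i\|\ge t)\le pe^{-t/L}$.
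\item \emph{Concentration in Hamming distance} \cite{marton}. In a product of $n$ probability spaces, two events of probability at least $1/n$ are within Hamming distance $\sqrt{2n\log n}$.
\end{enumerate}

\section{Proofs of Lemmas in Section \ref{sec:proofs}}
\subsection{Proof of Lemma \ref{lem:cov}}
Put $\xi_t=b_t-\E b_t$, $S_t=\Cov(b_t)$, $r_t=y_t-x_t^\top\E b_{t-1}$ and $K_t=\E r_t^4$. By \eqref{eq:moment}, $\sum_{t\le N}K_t\le CNK$. Let $L=\sqrt{NK}$. Since $r^2\le L+r^4/L$,
\begin{equation}\label{eq:noise}
\E[r_t^2x_tx_t^\top]\preceq L\Sigma+(pK_t/L)I .
\end{equation}
With $P_t=I-x_tx_t^\top/p$, we have $\xi_t=P_t\xi_{t-1}+(x_tr_t-\E x_tr_t)/p$. As $\xi_{t-1}$ is centered and independent of $(x_t,y_t)$,
\[
S_t\preceq\E[P_tS_{t-1}P_t]+p^{-2}\E[r_t^2x_tx_t^\top],\qquad \E P_t^2\preceq I-\Sigma/p .
\]
Induction with \eqref{eq:noise} gives $S_t\preceq p^{-1}(L+\sum_{l\le t}K_l/L)I$. In particular, $x^\top S_tx\le CL$ whenever $\|x\|^2\le p$. Taking traces instead gives
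\[
\tr S_t\le\tr S_{t-1}-\tr(\Sigma S_{t-1})/p+\E r_t^2/p .
\]
Hence $\sum_{t<N}\tr(\Sigma S_t)\le CN\sqrt K$. The first claim follows from the Cauchy--Schwarz inequality and $\sum_ta_t^2\le A^2/N$.

Next write $\xi_t=(I-\Sigma/p)\xi_{t-1}+\zeta_t/p$, where $\zeta_t$ is $x_t(r_t-x_t^\top\xi_{t-1})$ minus its conditional mean given the past. With $\lambda=p/N$, the preceding bounds give
\[
\E\zeta_t\zeta_t^\top\preceq(CL+NK_t/L)(\Sigma+\lambda I).
\]
Now $\hat\beta-\E\hat\beta=\sum_lg_l(\Sigma)\zeta_l$, where $g_l(z)=p^{-1}\sum_{t=l}^{N-1}a_t(1-z/p)^{t-l}$. On $[0,p]$,
\[
|g_l(z)|\le\frac AN\min\Bigl\{\frac1z,\frac1\lambda\Bigr\}\le\frac{2A}{N(z+\lambda)} .
\]
The $\zeta_l$ are martingale differences, so $S\preceq CA^2(L/N)(\Sigma+\lambda I)^{-1}$.

\subsection{Proof of Lemma \ref{lem:priors}}
For $-6k<j\le6k$, put
\[
\theta_j=\frac{\pi j}{12k},\qquad q_j=Q_k(\cos^2\theta_j),\qquad t_j=1+288k^2\sin^2\theta_j .
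\]
For $0\le l\le k$, the quantity $q_j^4t_j^l$ is a trigonometric polynomial of degree at most $5k$ in $2\theta_j$. Hence $\sum_j(-1)^jq_j^4t_j^l=0$. Let $\nu_1$ and $\nu_0$ be $W^{-1}\sum q_j^4\delta_{t_j}$, summed over even and odd $j$ respectively, where $W$ is the common total mass. Their first $k$ moments agree.

Since $|\sin\theta_j|\ge|j|/(6k)$, we have $t_j\ge8j^2$. By \eqref{eq:Q}, $q_j^2\le\min\{1,9/j^2\}$ and $q_j^2t_j\le73$. Thus $1\le W\le C$, and the means are bounded. Finally, $q_0=t_0=1$ gives
\[
W\int t^{-1}d(\nu_1-\nu_0)\ge1-\sum_{j\ne0}\frac1{8j^2}\ge\frac12 .
\]

\subsection{Proof of Lemma \ref{lem:white}}
We use the Gaussian perturbation argument for margin bounds \cite{ls}. Fix a power of two $s$ with $2\le s\le\sqrt{Rn}$. Apply (P2) with $\delta=n^{-2}$,
\[
f_b(x)=1\{|b^\top x|>2s\},\qquad \Pi=\mathcal N(0,\varsigma^2I),\qquad \varsigma^2=\frac{s^2}{4p\log s}.
\]
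For $\|\theta\|\le1$, put $b=\hat A^{-1/2}\theta$ and $\Pi'=\mathcal N(b,\varsigma^2I)$. Then $\|b\|\le1$, $P_n(b^\top x)^2\le1$, and $\mathrm{KL}(\Pi'\|\Pi)\le2p(\log s)/s^2$. For each $x$, the Gaussian perturbation changes $b^\top x$ by more than $s$ with probability at most $2/s^2\le1/2$. Therefore
\[
\frac{1-e^{-1}}2\,\P(|w^\top\theta|>3s)\le\frac3{s^2}+\frac{2R\log s}{s^2}+\frac{2\log n}n\le\frac{C\log s}{s^2}.
\]
By a union bound, this holds for all such $s$ and $\theta$ with probability $1-O(1/n)$. Since $|w^\top\theta|\le\sqrt{Rn}$, integrating the tail gives both claims.

\subsection{Proof of Lemma \ref{lem:compose}}
We first treat products. Let $U,U'$ be networks that use only $\mathcal S$ and are bounded by $H$. Split $\mathcal S$ into $J$ groups of at most $\lceil n/J\rceil$ indices. For $I\subset\{1,\dots,J\}$, let $U'_I$ be $U'$ with the groups in $I$ replaced by new observations. With the coefficients $c_j$ of $Q_k$, put
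\[
r_j=(1-\alpha/4)^{j/k},\qquad \mu_I=\sum_{j=0}^kc_j(1-r_j)^{|I|}r_j^{J-|I|}.
\]
For each fixed $o$, (P1) gives
\[
\E\sum_I\mu_IU(o)U'_I(o)=\bar U(o)\bar U'(o)+\sum_{d\ge1}\lambda_dQ_k\bigl((1-\alpha/4)^{d/k}\bigr).
\]
For $d\ge1$ we have $1-(1-\alpha/4)^{d/k}\ge\alpha/(4k)$. By \eqref{eq:Q}, the last sum is at most $H^2/\sqrt{k\alpha}$ in absolute value.

Now discard the terms with $|I|>\alpha J/2$. Since $1-r_j\le\alpha/4$, Chebyshev's inequality shows that the expectation changes by at most $4\cdot6^kH^2/(\alpha^2J)$. For $n\ge J$, each remaining term needs at most $\alpha n$ new observations, which we take from $\mathcal S'$. Choosing $k$ and then $J$ large gives a network of bounded size whose mean approximates $\bar U\bar U'$ to any prescribed accuracy.

Suppose $|U|\le H$. By Bernstein polynomials, $f(o,u)$ is within $\epsilon/2$ of some $\sum_{l\le L}f_l(o)u^l$ on $|u|\le H$. Here $L$ and the bounds on the $f_l$ depend only on $H$, $\epsilon$, and the bound and modulus of $f$. Split $\mathcal S'$ into $L$ parts. Applying the product construction successively, with one new part each time, approximates $\bar U^2,\dots,\bar U^L$ to any prescribed accuracy. Combining these networks with the coefficients $f_l$ gives $F$.

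\subsection{Proof of Lemma \ref{lem:conc}}
Let $W$ be the matrix with rows $w(o_i)^\top$. By (P3), the event $\mathcal E=\{\|W\|\le C\sqrt n\log n\}$ has probability tending to one. Take two samples in $\mathcal E$ that differ on a set $\mathcal D$ of $d$ indices. Let $\mathbf F$ and $\tilde{\mathbf F}$ be the vectors $(F(o_i))_{i\le n}$ computed from them. We claim that
\[
\|\mathbf F-\tilde{\mathbf F}\|\le(\log n)^C\sqrt d,
\]
with $C$ depending only on the size of $F$, $C_0$ and $R$. This holds for (N1), and it is preserved by (N2) because networks are bounded.

For (N3), the coordinates in $\mathcal D$ contribute at most $2H\sqrt d$. The vector $\sum_{i\in I_l}w(o_i)F_l(o_i)$ changes in norm by at most
\[
C\sqrt n\log n\,\bigl(\|\mathbf F_l-\tilde{\mathbf F}_l\|+2\sqrt d\sup|F_l|\bigr).
\]
Outside $\mathcal D$, this change is multiplied by a submatrix of $W/n$, and clipping does not increase it. The claim follows by induction.

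For $d\le\sqrt{2n\log n}$ and large $n$, the two values of $Z$ thus differ by less than $n^{-1/5}$. Apply (P4) to the intersections of $\mathcal E$ with level sets of $Z$. It shows that $Z$ is within $n^{-1/5}$ of its median with probability at least $\P(\mathcal E)-2/n$. Since $Z$ is bounded, the lemma follows.

\subsection{Proof of Lemma \ref{lem:code}}
The characteristic function $\hat\nu$ is proportional to the fourfold convolution of $1_{[-1/4,1/4]}$. It is nonnegative and supported in $[-1,1]$. So the densities $\nu(u)(1\pm\sin3u)$ have equal characteristic functions on $[-2,2]$. They also give $u^2$ the same law, with a finite mean $\sigma^2$.

\subsubsection*{Part (a)}
Let $I$ be a set of at most $d_t^{1/3}$ indices in one block. The moment $\E\prod_{i\in I}b_i^{t-1}=\E\prod_{i\in I}\sin z_i$ is a linear combination of terms
\[
\prod_l\E\exp\Bigl(\mathrm i\,u_l\sum_{i\in I}\pm(G_t)_{li}\Bigr).
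\]
All frequencies lie in $[-1,1]$, so these terms do not depend on $b^t$. Such moments determine the joint law of signs.

\subsubsection*{Part (b)}
We show by induction that within any one block at level $t$,
\[
(b^t)^\top\bar v^t/d_t\to\kappa_t>0,\qquad \|\bar v^t\|^2/d_t\to q_t
\]
in probability, uniformly in $b^t$. At level zero, $\kappa_0=q_0=1$. The ratios are bounded, so the limits also hold for averages over blocks.

Let $G$ be a block of size $d=d_t$. It is replaced by zero with probability $o(1)$, so we may take it to be Gaussian. Write $b,v$ for the corresponding parts of $b^{t-1},\bar v^{t-1}$. We have $\|u\|^2/d\to\sigma^2$. Given $u$, the pairs $(z_i,b_i)$ are i.i.d., with $z_i\sim\mathcal N(0,\|u\|^2/d)$ and
\[
\E[z_i\mid b_i,u]=b_i\E[z_i\sin z_i\mid u]=b_i\{\sigma^2e^{-\sigma^2/2}+o_P(1)\}.
\]
Given $(u,b)$, the $z_i$ are independent of each other and of $v$. The induction hypothesis therefore gives $z^\top v/\|u\|^2\to\mu:=\kappa_{t-1}e^{-\sigma^2/2}>0$.

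Given $(u,z)$, the vector $v$ is independent of $G$. Hence, in law,
\[
Gv=\frac{z^\top v}{\|u\|^2}\,u+\frac{\|v\|}{\sqrt d}\Bigl(I-\frac{uu^\top}{\|u\|^2}\Bigr)g,
\]
with an independent standard Gaussian vector $g$. This differs from $\mu u+\sqrt{q_{t-1}}\,g$ by $o_P(\sqrt d)$ in norm. The law of large numbers gives both limits, with
\[
\kappa_t=\int\nu(u)\sin(3u)\,\E\tanh(\mu u+\sqrt{q_{t-1}}\,g_1)\,du .
\]
Using $\tanh u=\int_0^\infty\sin(\lambda u)/\sinh(\pi\lambda/2)\,d\lambda$, we obtain
\[
\kappa_t=\frac12\int_0^\infty\frac{\hat\nu(3-\lambda\mu)\,e^{-\lambda^2q_{t-1}/2}}{\sinh(\pi\lambda/2)}\,d\lambda>0 .
\]

\end{document}
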